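\documentclass{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbR}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fg}{\mathfrak g}
\newcommand{\om}{\omega}
\newcommand{\ka}{\kappa}
\newcommand{\ve}{\varepsilon}
\newcommand{\tchi}{\tilde\chi}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}
\title{Local limit theorems for Markov shifts on groups of polynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the local limit theorem (LLT) for products $S_n=f_1f_2\cdots f_n$ of bounded, weakly dependent, non-stationary random elements of a group $G$. The group can be any connected Lie group of polynomial growth or any finitely generated group of polynomial growth. The factors may depend on the entire past of an inhomogeneous Markov chain, need not have densities, and may have a constant non-zero drift.

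The result appears to be new already for iid factors. There it gives $n^{D/2}\mu^{*n}\to c\cdot\mathrm{Haar}$ for every centered, aperiodic, compactly supported $\mu$, where $D$ is the degree of growth. For H\"older cocycles over Gibbs measures we show that the mixing LLT holds unless the cocycle is cohomologous to one with values in a coset of a proper closed subgroup. This appears to be new already for the Heisenberg group. The proof does not use Fourier inversion.
\end{abstract}
\maketitle

\section{Introduction}

A local limit theorem describes the law of a long sum, or product, on sets of bounded size. For real valued sums the theory now extends far beyond independence and stationarity. Guivarc'h and Hardy \cite{GH} treated Gibbs measures, and Dolgopyat and Sarig \cite{DS} treated inhomogeneous Markov chains. Dolgopyat and Hafouta \cite{DH} and Hafouta \cite{Haf} allowed summands which depend on the entire path. See \cite{HPW} for weaker ellipticity conditions and \cite{HafGL} for real valued functionals of matrix products. These works rest on Fourier inversion on the line, and they identify the obstruction to the LLT as reducibility to a smaller range.

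The corresponding question for products in a non-commutative group goes back to Kawada and It\^o \cite{KI}, who answered it for compact groups. Groups of polynomial growth are the natural setting for a Gaussian answer. Alexopoulos proved the LLT for centered iid products on such groups when the group is discrete \cite{Al1} or the law has a density \cite{Al2}. Without a density, for instance when finitely many steps generate a dense subgroup, the problem is much harder, and it has been solved for two main families.
\begin{itemize}
\item For Euclidean motions it was solved by Varj\'u \cite{Var}, after work of Kazhdan and Guivarc'h in the plane.
\item For simply connected nilpotent groups it was solved by B\'enard and Breuillard \cite{BB}, after \cite{Br,DiH,Ho}.
\end{itemize}
For dependent factors we know of sharp local asymptotics on non-abelian nilpotent groups only in special models, such as symmetric walks on covering graphs \cite{Ish}.

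In this paper we prove one theorem for all connected Lie groups and all finitely generated groups of polynomial growth (Theorem \ref{Main}). It allows singular laws, drift, infinite memory and time dependence. Theorems \ref{iid}--\ref{Gibbs} specialize it to random walks, inhomogeneous Markov chains and Gibbs measures.

We do not recover all of the earlier results. Our factors are bounded, while \cite{BB,Var} assume only moment conditions. In the non-stationary case we assume irreducibility uniformly in time. For $G=\bbR$ this is stronger than the conditions of \cite{DS,DH,Haf}, and it forces the variance to grow linearly.

\subsection{Outline of the proof}
The first half of the proof concerns sets of a large but fixed size $R$. We compare $S_n$ with a hypoelliptic diffusion by Lindeberg's method, after a martingale correction in the manner of Gordin \cite{Gor}. The total error turns out to be at most $C/R$ times the quantity being estimated. It can therefore be absorbed, which gives both the sharp upper bound and the LLT at scale $R$ (Proposition \ref{Large}). Self-improving estimates of this type are familiar from Berry--Esseen theory \cite{Bol}, and comparison with a heat kernel is also the strategy of \cite{Al1,Al2}. The filtration which accounts for the drift is that of \cite{BB}.

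The second half shows that $S_n$ is equidistributed inside such sets. By polynomial growth, a smoothed version of the walk gains only a logarithmic amount of entropy. So at most times its density is nearly invariant under right multiplication by certain elements, as in the entropy proofs of the Liouville property \cite{Av,BDKY}. We convert this into left invariance, one normal subgroup at a time, in the spirit of Margulis \cite{Mar}. When there are no central elements to use, we produce the required elements as short words by a version of the Solovay--Kitaev commutator scheme \cite{DN}, an idea which is also used in \cite{Var}. The upper bound from the first half turns the resulting $L^1$ estimates into local ones.

\section{Preliminaries and main results}

Constants $c,C>0$ may change from line to line, and $O(m^{-\infty})$ means $O(m^{-A})$ for every $A$.

\subsection{The groups}
\begin{assumption}\label{AssG}
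$G$ is a Lie group, possibly of dimension zero, and either

(a) $G$ has finitely many components and polynomial volume growth, or

(b) $G$ is compactly generated and has a nilpotent subgroup of finite index.
\end{assumption}

This assumption passes to quotients by closed normal subgroups. By Gromov's theorem, (b) covers all finitely generated groups of polynomial growth. We use the following known facts.

\smallskip
(G1) $G$ is unimodular and has polynomial growth, and the eigenvalues of every $\Ad g$ have modulus one \cite{Gui,Jen}. An irreducible linear group with the last property is relatively compact \cite{CG}.

(G2) There is a proper continuous homomorphism $\pi:G\to N\rtimes K$ with cocompact image, where $N$ is a simply connected nilpotent Lie group and $K$ is a compact group of automorphisms of $N$. This is Losert's embedding theorem \cite{Los}, applied to the quotient of $G$ by its maximal compact normal subgroup.
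\smallskip

Write $\pi(g)=(v(g),\ka(g))$, so that $v(gg')=v(g)\cdot\ka(g)v(g')$. We may assume that $\ka(G)$ is dense in $K$. The map $v:G\to N$ is a quasi-isometry. We give the Lie algebra $\fn$ of $N$ a $K$-invariant Euclidean structure, $N$ the corresponding Lebesgue measure, and $K$ its Haar probability measure. Choose $0\le\beta\in C_c(N\rtimes K)$ with $\int_G\beta(\pi(g)^{-1}x)\,dg=1$ for all $x$, and scale the Haar measure $dg$ so that $\int\beta=1$. Then
\begin{equation}\label{Haar}
\int_N\Phi=\int_G\int_{N\rtimes K}\Phi\big(v(g)\cdot\ka(g)y\big)\,\beta(y,\ka')\,dy\,d\ka'\,dg .
\end{equation}

Let $B$ be a compact symmetric neighborhood of $e$ which generates $G$. Let $d$ be a left invariant Riemannian distance on $G$, truncated at $1$. By (G1), $\Ad$ is block triangular with bounded diagonal blocks, so $\|\Ad g\|\le Cn^C$ on $B^n$. Hence, for $g\in B^n$ and $g_i,g_i'\in B$,
\begin{equation}\label{dist}
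d(g^{-1}xg,e)\le Cn^Cd(x,e),\qquad d(g_1\cdots g_n,g_1'\cdots g_n')\le Cn^C\sum_i d(g_i,g_i').
\end{equation}

\subsection{The setup and standing assumptions}
Let $\om_0,\xi_1,\xi_2,\dots$ be independent random elements of arbitrary measurable spaces. Given measurable maps $\Psi_j$ and $f_j$, put
$$
\om_j=\Psi_j(\om_{j-1},\xi_j),\qquad f_j=f_j(\om_{j-1},\xi_j)\in G,\qquad S_{k,n}=f_{k+1}\cdots f_n,\qquad S_n=S_{0,n}.
$$
We call $\om_j$ the state and $\xi_j$ the noise, and we set $\cF_k=\sigma(\om_0,\xi_1,\dots,\xi_k)$. We write $\bbP,\bbE$ for this process, and $\bbP_{k,\om},\bbE_{k,\om}$ for the process started from the state $\om$ at time $k$. The \emph{stationary case} is the one where the maps and the laws of $\xi_j$ and $\om_j$ do not depend on $j$.

A sequence $W_j=W_j(\om_{j-1},\xi_j)$ with values in a compact subset of $G$ or of a Euclidean space is called \emph{regular} if
$$
\sup_{k,\om,\om'}\bbE\, d(W_{k+m},W'_{k+m})=O(m^{-\infty}).
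$$
Here $W$ and $W'$ are computed from the states $\om$ and $\om'$ at time $k$, with the same noise.

\begin{assumption}\label{AssR}
The sequence $(f_j)$ is regular. We choose $B$ to contain all its values.
\end{assumption}

\begin{example}\label{Ex}
Let $(x_j)$ be an inhomogeneous Markov chain on standard Borel spaces whose transition probabilities satisfy $P_j(x,\cdot)\ge\delta\mu_j$, for some $\delta>0$ and probability measures $\mu_j$. Take $\om_j=(x_i)_{i\le j}$. Let $\xi_j$ include a coin which shows heads with probability $\delta$, in which case $x_j$ is drawn from $\mu_j$ regardless of the state. Two trajectories with the same noise agree from the first head on. Thus functions $f_j(\dots,x_{j-1},x_j)\in B$ are regular if their oscillation given the last $m$ coordinates is $O(m^{-\infty})$, uniformly in $j$. These are Markov shifts of the kind studied in \cite{Haf}, with time reversed.
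\end{example}

\begin{assumption}\label{AssD}
For every continuous homomorphism $\theta:G\to\bbR$, the mean $\bbE\,\theta(f_j)$ does not depend on $j$.
\end{assumption}

We say that $(f_j)$ is \emph{centered} if all these means vanish.

To state the last assumption, start from $\om$ at time $k$. Let $S'_{k,n}$ be obtained from $S_{k,n}$ by replacing $\xi_{k+1},\dots,\xi_{k+L}$ with independent copies. By \eqref{dist} and regularity, the limit $\gamma=\lim_nS'_{k,n}S_{k,n}^{-1}$ exists almost surely. Moreover, for fixed $L$ and uniformly in $k$ and $\om$,
\begin{equation}\label{hol}
\bbE\,d\big(\gamma,S'_{k,k+m}S_{k,k+m}^{-1}\big)=O(m^{-\infty}).
\end{equation}
Let $\lambda_{k,\om,L}$ be the law of $\gamma$. These elements play the role of the balances of hexagons in \cite{DS}.

\begin{assumption}[Uniform irreducibility]\label{AssI}
For every non-empty open $O\subset G$ there are $L$ and $M$ such that $\inf_{k,\om}\lambda_{k,\om,L}^{*M}(O)>0$.
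\end{assumption}

\subsection{The Gaussian kernels}
Let $V_1$ be a $K$-invariant complement of $[\fn,\fn]$, with an orthonormal basis $(X_\alpha)$. Let $v^{(1)}(g)$ be the $V_1$-component of $\log v(g)$. In any representation of $K$, let $\Pi$ denote the average over $K$. Since $\Pi v^{(1)}$ is a homomorphism, the \emph{drift} $\chi=\bbE\,\Pi v^{(1)}(f_j)$ does not depend on $j$. Define
$$
\fn_0=\fn_1=\fn,\qquad \fn_i=[\fn,\fn_{i-1}]+[\chi,\fn_{i-2}]\quad(i\ge2).
$$
These $K$-invariant ideals decrease to $0$, and $[\chi,\fn_i]\subset\fn_{i+2}$. The Jacobi identity gives $[\fn_i,\fn_j]\subset\fn_{i+j}$. Put $V_0=0$, and for $i\ge2$ choose a $K$-invariant complement $V_i$ of $\fn_{i+1}$ in $\fn_i$ such that
\begin{equation}\label{gen}
V_i\subset[V_1,V_{i-1}]+[\chi,V_{i-2}].
\end{equation}
We write $y^{(i)}$ for the $V_i$-component of $y\in\fn$, and we set
$$
D=\sum_i i\dim V_i .
$$
In the centered case $\chi=0$, and $D$ is the degree of volume growth of $G$ \cite{Gui}.

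Coefficients $(a_j,b_j)$ are \emph{admissible} if the $a_j$ are symmetric matrices with $cI\le a_j\le CI$ and the $b_j\in V_2$ are bounded. Consider the diffusion on $N$ which starts at the identity and has, at times in $(j-1,j]$, the left invariant generator
\begin{equation}\label{generator}
\tfrac12\sum_{\alpha,\alpha'}a_j^{\alpha\alpha'}X_\alpha X_{\alpha'}+b_j+\chi .
\end{equation}
By Lemma \ref{Heat} below, at time $n$ it has a smooth density $p_n$ with $\sup p_n\asymp n^{-D/2}$.

\subsection{Main results}
\begin{theorem}\label{Main}
Let Assumptions \ref{AssG}, \ref{AssR}, \ref{AssD} and \ref{AssI} hold. Then there are admissible $K$-invariant coefficients $(a_j,b_j)$ such that, for every $F\in C_c(G)$ and every real regular sequence $(W_j)$,
\begin{equation}\label{LLT}
\sup_{z\in G}\sup_\om\left|\bbE_{0,\om}\big[F(z^{-1}S_n)W_n\big]-p_n(v(z))\,\bbE[W_n]\int_GF\right|=o(n^{-D/2}).
\end{equation}
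In the stationary case the coefficients do not depend on $j$. If in addition $(f_j)$ is centered, then $n^{D/2}p_n(e)$ has a positive limit.
\end{theorem}

In the next three results $G$ is any group satisfying Assumption \ref{AssG}. Call a probability measure on $G$ \emph{aperiodic} if it is not supported on a coset $Ha$, where $H\ne G$ is a closed subgroup with $aHa^{-1}\subset H$.

\begin{theorem}\label{iid}
Let $f_j$ be iid with a compactly supported aperiodic law $\mu$. Then \eqref{LLT} holds. In particular, if $\mu$ is centered then $n^{D/2}\mu^{*n}$ converges vaguely to a non-zero Haar measure.
\end{theorem}

\begin{theorem}\label{Doeblin}
Let $\mathcal K$ be a weakly compact set of probability measures on $B$, none of which is supported on a coset of a proper closed subgroup. Let $(f_j)$ be an inhomogeneous Markov chain in $B$ with $P_j(x,\cdot)\ge\delta\mu_j$, where $\delta>0$ and $\mu_j\in\mathcal K$. Then \eqref{LLT} holds under Assumption \ref{AssD}.
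\end{theorem}

Next, let $(\Sigma,\sigma)$ be a topologically mixing two sided subshift of finite type, and let $\mu$ be the Gibbs measure of a H\"older potential. A H\"older function $f:\Sigma\to G$ is \emph{reducible} if there are a continuous $U:\Sigma\to G$, a closed subgroup $H\ne G$ and an element $a$ normalizing $H$ such that $U(x)f(x)U(\sigma x)^{-1}\in Ha$ for all $x$.

\begin{theorem}\label{Gibbs}
Let $f$ be H\"older and not reducible, and put $S_n(x)=f(x)f(\sigma x)\cdots f(\sigma^{n-1}x)$. Then there are constant admissible coefficients such that, for all $A_1,A_2\in C(\Sigma)$ and $F\in C_c(G)$,
$$
\sup_{z\in G}\left|\int A_1\,(A_2\circ\sigma^n)\,F(z^{-1}S_n)\,d\mu-p_n(v(z))\,\mu(A_1)\mu(A_2)\int_GF\right|=o(n^{-D/2}).
$$
If $f$ is centered then $n^{D/2}p_n(e)$ has a positive limit.
\end{theorem}

\subsection{Obstructions to the LLT}
In the centered case, aperiodicity in Theorem \ref{iid} and irreducibility in Theorem \ref{Gibbs} are also necessary. If they fail then $S_n$, respectively $US_n(U\circ\sigma^n)^{-1}$, lies in $Ha^n$. Along a subsequence these cosets leave every compact set or converge to a coset of $H$. In both cases they miss a fixed open set, which contradicts the LLT at $z=e$.

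\section{Some consequences of the standing assumptions}
The assumptions of Theorem \ref{Main} are in force until the end of Section \ref{SecLLT}.

\begin{lemma}\label{Length}
For every non-empty open $O$ there are $L_O$, $m_O$ and $C_O$ with the following property. If $\ell:G\to[0,\infty)$ is continuous and $\ell(gg')\le\ell(g)+\ell(g')$, then for all $k,\om$ and $m\ge m_O$,
$$
\inf_O\ell\le C_O\,\bbE_{k,\om}\,\ell\big(S'_{k,k+m}S_{k,k+m}^{-1}\big),
$$
where $S'$ is obtained by resampling the first $L_O$ noise variables.
\end{lemma}
\begin{proof}
Apply Assumption \ref{AssI} to a non-empty open set with compact closure in $O$. By \eqref{hol} the laws $\lambda_{k,\om,L}$ are uniformly tight. Using \eqref{hol} again, for large $m$ a product of $M$ independent copies of $S'_{k,k+m}S_{k,k+m}^{-1}$ lies in $O$ with probability bounded below. Now use subadditivity.
\end{proof}

\subsection{Conditionally independent blocks}\label{Blocks}
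Fix a reference state for each time. Given integers $L$, $J$ and $k_0\ge L$, put $k_i=k_0+2Li$ for $0\le i\le J$, and let $n\ge k_J$. Call $(k_i-L,k_i]$ the $i$-th \emph{separator}. Let $\cY_i$ be generated by the noise in the separators $0,\dots,i$, and put $\cY=\cY_J$.

Restart the process from the reference state at time $k_i-L$, keeping the noise. Let $g_{i+1}$ and $r_i$ be the resulting values of $S_{k_i,k_{i+1}}$ and $S_{k_i,n}$. Given $\cY$, the variables $g_1,\dots,g_i,r_i$ and the $\sigma$-algebra $\cF_{k_0}$ are independent. By regularity and \eqref{dist},
\begin{equation}\label{blocks}
\bbE\big[d(S_{k_0,n},g_1\cdots g_ir_i)\,\big|\,\cF_{k_0-L}\big]\le(n-k_0)^C\,O(L^{-\infty}).
\end{equation}

\begin{lemma}\label{Switch}
Let $G$ act continuously on the right by linear isometries of a normed space. Let $h$ and $h'$ be random vectors which are $\cY_i$- and $\cY$-measurable, respectively, where $i<J$. If $L\ge\max(L_O,m_O)$ then
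$$
\inf_{\gamma\in O}\|h\gamma-h\|\le2C_O\,\bbE\big[\|hg_{i+1}-h'\|\,\big|\,\cY_i\big].
$$
\end{lemma}
\begin{proof}
Resampling the first $L_O$ noise variables after time $k_i$ turns $g=g_{i+1}$ into a variable $g'$ with the same law given $\cY$. We have $\|hg'g^{-1}-h\|\le\|hg'-h'\|+\|hg-h'\|$. Apply Lemma \ref{Length} to $\ell(\gamma)=\|h\gamma-h\|$, conditionally on $\cY_i$.
\end{proof}

\begin{lemma}\label{Twist}
Let $(W_j)$ be regular, with values in a finite dimensional orthogonal representation of $K$. Then, uniformly in $k$ and $\om$,
$$
\bbE_{k,\om}[\ka(S_{k,j-1})W_j]=\Pi\,\bbE W_j+O((j-k)^{-\infty}).
$$
\end{lemma}
\begin{proof}
On the invariant vectors this follows from regularity, so assume that there are none. Since the unit sphere is compact, there are finitely many open sets $O$ such that $\max_O\inf_{\gamma\in O}|h\ka(\gamma)-h|\ge c|h|$ for all row vectors $h$.

Use the blocks with $L=\lfloor\sqrt{j-k}\rfloor$, $J=\lfloor L/4\rfloor$, $k_0=k+L$ and $n=j-1$. Given $h_0$, define $h_{i+1}=h_i\bbE[\ka(g_{i+1})|\cY]$, which is $\cY_{i+1}$-measurable. Then
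$$
|h_i|^2-|h_{i+1}|^2=\bbE\big[|h_i\ka(g_{i+1})-h_{i+1}|^2\,\big|\,\cY\big],
$$
so Lemma \ref{Switch} gives $\bbE|h_{i+1}|^2\le(1-c)\bbE|h_i|^2$. Hence $\bbE\|\bbE[\ka(g_1\cdots g_J)|\cY]\|\le Ce^{-cJ}$.

At a cost of $O((j-k)^{-\infty})$ we may replace $S_{k_0,j-1}$ by $g_1\cdots g_Jr_J$, and $W_j$ by its value for the process restarted at time $k_J-L$. Conditional independence completes the proof.
\end{proof}

\subsection{The coefficients}
By Lemma \ref{Twist}, the functions
$$
c_k(\om)=\sum_{j>k}\bbE_{k,\om}\big[\ka(S_{k,j-1})(v^{(1)}(f_j)-\chi)\big]\in V_1
$$
are uniformly bounded. The sequence $c_j=c_j(\om_j)$ is regular. Indeed, take two trajectories with the same noise from time $j-m$ on. The first $m$ terms of their series differ by $O(m^{-\infty})$ in $L^1$, and the tails are $O(m^{-\infty})$. Define $\zeta_j\in\fn$ by
\begin{equation}\label{zeta}
e^{\zeta_j}e^{\chi}=e^{-c_{j-1}}\,v(f_j)\,e^{\ka(f_j)c_j}.
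\end{equation}
Then $(\zeta_j)$ is regular, and $\zeta_j^{(1)}=v^{(1)}(f_j)-\chi+\ka(f_j)c_j-c_{j-1}$ has mean zero given $\cF_{j-1}$. Put
$$
a_j^\circ=\Pi\,\bbE\big[\zeta^{(1)}_j\otimes\zeta_j^{(1)}\big],\qquad b_j=\Pi\,\bbE\,\zeta_j^{(2)}.
$$

\begin{lemma}\label{Ell}
There is $m$ such that $a_j:=\frac1m(a_j^\circ+\dots+a_{j+m-1}^\circ)\ge cI$ for all $j$.
\end{lemma}
\begin{proof}
For a unit vector $\theta\in V_1$ define a seminorm by $|y|_\theta^2=\int_K\langle\theta,\ka y\rangle^2d\ka$. The action $g\cdot y=v^{(1)}(g)+\ka(g)y$ of $G$ on $V_1$ is isometric for this seminorm. It commutes with translation by $\chi$, and every point is within bounded distance of the orbit of $0$. Note also that $\sum_\alpha|X_\alpha|_\theta^2=1$. So there are finitely many open sets $O$ such that $\max_O\inf_{\gamma\in O}|\gamma\cdot y-y|_\theta\ge1$ for all $\theta$ and all $|y|\le\sup|c_k|$.

Write $S=S_{k,k+m}$. Then
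$$
\Delta:=S\cdot(c_{k+m}-m\chi)-c_k=\sum_{j=k+1}^{k+m}\ka(S_{k,j-1})\zeta_j^{(1)}
$$
is a sum of martingale differences, so $\bbE|\Delta|_\theta^2=\sum_j\langle a_j^\circ\theta,\theta\rangle$. Let $\ell(g)=|g\cdot c_k-c_k|_\theta$, and let primes denote resampling. We have
$$
\ell(S'S^{-1})=|S^{-1}\cdot c_k-S'^{-1}\cdot c_k|_\theta\le|\Delta|_\theta+|\Delta'|_\theta+|c_{k+m}-c'_{k+m}|.
$$
Lemma \ref{Length} now gives $1\le C\big(\sum_j\langle a_j^\circ\theta,\theta\rangle\big)^{1/2}+O(m^{-\infty})$. Take $m$ large.
\end{proof}

These $(a_j,b_j)$ are the coefficients in Theorem \ref{Main}. They are constant in the stationary case. Set
$$
\hat\zeta_j=\ka(S_{j-1})\zeta_j,\qquad \eta_j=\big(\hat\zeta_j^{(1)}\otimes\hat\zeta_j^{(1)}-a_j,\ \hat\zeta_j^{(2)}-b_j\big).
$$
The sums of $a_j^\circ-a_j$ over intervals are bounded. So by Lemma \ref{Twist}, for every initial state and all $k<n$,
\begin{equation}\label{second}
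\Big|\sum_{j=k+1}^n\bbE[\eta_j|\cF_k]\Big|\le C.
\end{equation}

\section{Non-autonomous heat kernel estimates}

We work in the space-time group $\tilde N=N\times\bbR$. Put $\tchi=(\chi,1)$ and write the elements of $\tilde N$ as $z=\exp(y+t\tchi)$ with $y\in\fn$. The set where $t$ takes a given value is called a \emph{slice}. Translations and inversion preserve the Lebesgue measures of the slices.

Let $\delta_r$ multiply $y^{(i)}$ by $r^i$ and $t$ by $r^2$. By the properties of the filtration, the group law $z*_rz'=\delta_r^{-1}(\delta_rz\cdot\delta_rz')$ is a polynomial in $z$, $z'$ and $1/r$. Hence the $K$-invariant function $\|z\|=\max(1,|t|^{1/2},\max_i|y^{(i)}|^{1/i})$ satisfies
\begin{equation}\label{quasi}
\|z^{-1}\|=\|z\|,\qquad\|zz'\|\le C\max(\|z\|,\|z'\|).
\end{equation}
A product of $j$ elements of a fixed compact set has norm $O(j)$, because after applying $\delta_{Cj}^{-1}$ all its partial products stay in the Euclidean unit ball. For $|t|\ge1$ define
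$$
w(z)=|t|^{1/2}\|z\|^{-D-1}\le|t|^{-D/2}.
$$
The integral of $w$ over a slice is at most $C$. The part where $\|z\|\ge\Lambda|t|^{1/2}$ contributes at most $C/\Lambda$.

Replacing $\chi$ by $\tchi$ in \eqref{generator} lifts the diffusion to a process $Y_t$ on $\tilde N$.

\begin{lemma}\label{Heat}
For admissible coefficients and $T\ge1$, the variable $Y_T$ has a density $q$ on its slice. The functions $T^{D/2}q\circ\delta_{\sqrt T}$ form a bounded set in the Schwartz space, with bounds depending on the coefficients only through the admissibility constants. Consequently, if $u(z)=q(z)$ or $u(z)=q(z^{-1})$, then for unit vectors $A_l\in\fn_{i_l}$, viewed as left invariant fields,
\begin{equation}\label{deriv}
|A_1\cdots A_su|\le C_s\,T^{-(i_1+\dots+i_s)/2}\,w\qquad(s\ge0).
\end{equation}
\end{lemma}
\begin{proof}
We follow the probabilistic proof of H\"ormander's theorem, taking care to use no regularity in time. Rescaling by $r=\sqrt T$ gives a diffusion of the same form on $[0,1]$ for the law $*_r$, with coefficients $a(t),b(t)$. In this proof brackets refer to $*_r$, and all bounds are uniform in $r\ge1$. The linear relations expressing \eqref{gen} do not depend on $r$.

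The coordinates of $Y_t$ are finite sums of iterated integrals with bounded deterministic integrands. So all their Malliavin--Sobolev norms are bounded. Up to a unipotent change of basis which is polynomial in $Y_1$, the Malliavin matrix of the spatial part of $Y_1$ is
$$
\mathcal C=\int_0^1\Ad(Y_t)a(t)\Ad(Y_t)^*dt .
$$
By \cite[Lemma 2.3.1, Propositions 2.1.4 and 2.1.5]{Nua}, the Schwartz bounds follow once we show that $\bbP(\langle\mathcal C\theta,\theta\rangle\le\ve)=O(\ve^A)$ for every $A$, uniformly in unit vectors $\theta\in\fn$.

For $V\in\fn$ put $U_V(t)=\langle\theta,\Ad(Y_t)V\rangle$. The $\frac13$-H\"older norm of $U_V$ has bounded moments of all orders, and
\begin{equation}\label{Ito}
dU_V=\sum_\alpha U_{[X_\alpha,V]}\,dM^\alpha+\Big(\tfrac12\sum a^{\alpha\alpha'}U_{[X_\alpha,[X_{\alpha'},V]]}+U_{[b,V]}+U_{[\tchi,V]}\Big)dt,
\end{equation}
where $M$ is a Gaussian martingale with covariance $a(t)dt$. Call a random quantity \emph{small} if, for some $c>0$, it is at most $\ve^c$ on the event $\{\langle\mathcal C\theta,\theta\rangle\le\ve\}$, outside a set of probability $O(\ve^A)$ for every $A$. Call $V$ small if $\sup|U_V|$ is small. By interpolation with the H\"older norm, it is enough that $\int U_V^2$ or $\sup_t|\int_0^tU_V|$ be small. Since $a\ge cI$, every $X_\alpha$ is small.

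Suppose that $V$ is small. The quadratic variation of $U_V$ equals $U_V(1)^2-U_V(0)^2-2\int U_V\,dU_V$, which is small by the exponential martingale inequality. Since $a\ge cI$, all $[X_\alpha,V]$ are small. Repeating this, all $[X_\alpha,[X_{\alpha'},V]]$ are small. As $V_2\subset[V_1,V_1]$, so is $[V',V]$ for $V'\in V_2$. The martingale in \eqref{Ito} is small by the exponential inequality. Therefore $\sup_t|\int_0^tU_{[\tchi,V]}|$ is small, and so $[\tchi,V]$ is small.

By \eqref{gen}, all the vectors of a basis of $\fn$ are small. Since $U_V(0)=\langle\theta,V\rangle$ and $|\theta|=1$, this gives the required bound on the probability. Finally, \eqref{deriv} follows because the left invariant fields of $*_r$ have polynomial coefficients which are bounded uniformly in $r$.
\end{proof}

Suppose that the coefficients are constant. As $r\to\infty$ the rescaled diffusions converge in law to the diffusion for the group law $*_\infty$. By the lemma, their densities converge in the Schwartz space. If also $\chi=0$, then $V_1$ generates the limiting Lie algebra. The support theorem then shows that the limiting densities $p_t^\infty$ are positive on open dense sets. Hence
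$$
n^{D/2}p_n(e)\to p_1^\infty(e)=\int p^\infty_{1/2}(y)\,p^\infty_{1/2}(y^{-1})\,dy>0,
$$
which is the last assertion of Theorem \ref{Main}.

\section{The local limit theorem on large bounded sets}

For $R\ge1$ let $q_R$ be the density of $Y_{R^2}$ for the coefficients $a=I$, $b=0$. Put $\phi_R(z)=q_R(z^{-1})$, which is a $K$-invariant probability density on the slice $-R^2$. For $g\in G$ put $\Phi_R(g)=\phi_R(v(g),-R^2)$. By \eqref{Haar} and \eqref{deriv}, $\int_G\Phi_R=1+O(1/R)$.

\begin{proposition}\label{Large}
(i) For all $k,\om,z$ and $n\ge1$ we have $\bbP_{k,\om}(S_{k,k+n}\in zB)\le Cw(v(z),n)\le Cn^{-D/2}$.

(ii) For every real regular sequence $(W_j)$,
$$
\lim_{R\to\infty}\limsup_{n\to\infty}\,n^{D/2}\sup_{z,\om}\big|\bbE_{0,\om}[\Phi_R(z^{-1}S_n)W_n]-p_n(v(z))\bbE W_n\big|=0.
$$
\end{proposition}
\begin{proof}
All our estimates are uniform in the starting time, so we take $k=0$. Expectations are taken from a fixed initial state, and the constants $C$ do not depend on $R$. Put $\tilde S_j=(v(S_j),j)$ and $T_j=n-j+R^2$, and let $x$ lie in the slice $-T_0$.

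\smallskip
\emph{Step 1: Lindeberg's method.} On the slice $-T_j$ define $u_j(z)=\bbE\,\phi_R(zY_j^{-1}Y_n)$. This is the density at $z^{-1}$ of an admissible diffusion of duration $T_j$. So $u_j$ satisfies \eqref{deriv} with $T=T_j$, and so does $\hat u_j(z)=u_j(ze^{\tchi})$. Put $Z_j=x\tilde S_je^{\ka(S_j)c_j}$. By \eqref{zeta},
$$
Z_j=Z_{j-1}e^{\hat\zeta_j}e^{\tchi},\qquad\text{and so}\qquad u_j(Z_j)=\hat u_j(Z_{j-1}e^{\hat\zeta_j}).
$$
Similarly, write $Y_{j-1}^{-1}Y_j=e^{\zeta^*}e^{\tchi}$, so that
\begin{equation}\label{rec}
u_{j-1}(z)=\bbE\,\hat u_j(ze^{\zeta^*}).
\end{equation}
The variable $\zeta^*$ has bounded moments of all orders. Its $V_1$-component has mean $0$ and covariance $a_j$. Its $V_2$-component has mean $b_j$, because L\'evy areas are centered.

Expand $\hat u_j$ to second order at $Z_{j-1}$ in both expressions. By \eqref{quasi}, $w(ze^{\zeta})\le C\|e^\zeta\|^{D+1}w(z)$, so \eqref{deriv} controls the remainders and all terms of weight at least three. The terms of weight one have mean zero. We get
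$$
\bbE[u_j(Z_j)-u_{j-1}(Z_{j-1})]=\bbE\langle\eta_j,\psi_j\rangle+O(T_j^{-3/2})\,\bbE w(Z_j),
$$
where the $\cF_{j-1}$-measurable vector $\psi_j$ consists of the values at $Z_{j-1}$ of $\frac12X_\alpha X_{\alpha'}\hat u_j$ and of the $V_2$-derivatives of $\hat u_j$.

Let $\mathcal D$ be one of these operators of weight two. Conjugation by $e^{\tchi}$ or by an element of $N$ changes $\mathcal D$ only by terms of weight at least three. So by \eqref{rec} and \eqref{deriv}, the numbers
$$
\mathcal D\hat u_{j+1}(Z_j),\quad\mathcal Du_j(Z_j),\quad\mathcal Du_j(Z_{j-1}e^{\tchi}),\quad\mathcal D\hat u_j(Z_{j-1})
$$
differ by $O(T_j^{-3/2}w(Z_j))$. That is, $|\psi_{j+1}-\psi_j|\le CT_j^{-3/2}w(Z_j)$. Summation by parts and \eqref{second} give
$$
\Big|\sum_{j=1}^n\bbE\langle\eta_j,\psi_j\rangle\Big|\le C|\psi_1|+C\sum_{j=1}^{n-1}\bbE|\psi_{j+1}-\psi_j|.
$$
Removing the corrections $c_0$ and $c_n$ at the two ends costs one derivative. Since $\sum_jT_j^{-3/2}\le C/R$, we conclude that
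\begin{equation}\label{Lind}
\big|\bbE\,\phi_R(x\tilde S_n)-u_0(x)\big|\le\frac CR\max_{0\le j\le n}\bbE\,w(x\tilde S_j).
\end{equation}

\emph{Step 2: absorbing the error.} Let $M_n$ be the least number such that $\bbE\,\phi_R(x'\tilde S_j)\le M_nw(x')$ for all $j\le n$ and all $x'$ in the slice $-(j+R^2)$. It is finite because $\phi_R\le Cw$ and the steps are bounded.

For $y$ in the slice $-(n-j)$ put $\bar w(y)=T_j^{1/2}\max(\|y\|,T_j^{1/2})^{-D-1}$. At least half of the mass of $\phi_R$ lies in $\{\|\cdot\|\le CR\}$. So by \eqref{quasi}, $w(z)\le C\int\bar w(y)\phi_R(y^{-1}z)\,dy$ on the slice $-T_j$. Therefore
\begin{equation}\label{conv}
\bbE\,w(x\tilde S_j)\le CM_n\int\bar w(y)\,w(y^{-1}x)\,dy\le CM_nw(x).
\end{equation}
For the last inequality, note that one of $y$ and $y^{-1}x$ has norm at least $c\|x\|$. The corresponding factor is at most $Cw(x)$, and the other factor has a bounded integral.

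Since $u_0\le Cw$, applying \eqref{Lind} and \eqref{conv} to all lengths up to $n$ gives $M_n\le C+CM_n/R$. Hence there is $R_0$ such that $M_n\le C$ for all $n$ and all $R\ge R_0$.

\smallskip
\emph{Step 3: conclusion.} Take $x=(v(z),n+R^2)^{-1}$. If $R=R_0$ and $S_n\in zB$, then $w(x\tilde S_n)\ge c$. So (i) follows from \eqref{conv}. It implies that for all $g\in G$ and measurable $\Theta\ge0$,
\begin{equation}\label{amalgam}
n^{D/2}\,\bbE\,\Theta(gS_n)\le C\int_G\sup_{b\in B}\Theta(zb)\,dz.
\end{equation}

By $K$-invariance, $\phi_R(x\tilde S_n)=\Phi_R(z^{-1}S_n)$. By \eqref{deriv}, $u_0(x)=p_n(v(z))+O_R(n^{-(D+1)/2})$. So \eqref{Lind} and \eqref{conv} prove (ii) for $W=1$.

For general $W$, fix $L$. By \eqref{deriv} and \eqref{amalgam}, $\bbE|\Phi_R(z^{-1}S_n)-\Phi_R(z^{-1}S_{n-L})|\le C_LR^{-1}n^{-D/2}$. By regularity, $\bbE[W_n|\cF_{n-L}]$ differs from the mean of $W_n$ under $\bbP$ by $O(L^{-\infty})$. Let $n$, then $R$, then $L$ tend to infinity.
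\end{proof}

\section{An approximation lemma}

The next lemma finds an element whose whole conjugacy class can be approximated by short words. It is the only place where we need the distinction between cases (a) and (b) of Assumption \ref{AssG}.

\begin{lemma}\label{Words}
Let $G\ne\{e\}$ satisfy Assumption \ref{AssG}. There is $a\ne e$ with the following property. For every neighborhood $V$ of $e$ and every $\ve>0$ there are non-empty open sets $O_1,\dots,O_p$ and constants $q,C$ such that, for any choice of $\gamma_l\in O_l$, there are $a_1,\dots,a_q\in G$ satisfying:

(i) for every $z\in G$ there is $j$ with $az\in Vza_j$;

(ii) for every $\rho\in(0,1)$, each $a_j$ is within distance $\rho$ of a word of length at most $C\rho^{-\ve}$ in the $\gamma_l^{\pm1}$.
\end{lemma}
\begin{proof}
If $G$ is finite, let the $O_l$ be all the singletons and let the $a_j$ be all the elements.

Suppose that $G$ is infinite and has a nilpotent subgroup $G_1$ of finite index. We may take $G_1$ open and normal. Let $s$ be its class, and let $a=[g_1,[g_2,\dots,g_s]]\ne e$ with $g_i\in G_1$. (For $s=1$ this means $a=g_1$.) Let $t_1,\dots,t_q$ represent $G/G_1$. Take for the $O_l$ small neighborhoods in $G_1$ of the elements $t_j^{-1}g_it_j$, and let $a_j$ be the iterated commutator of the corresponding $\gamma_l$. Then $a_j$ is central in $G_1$. So for $z\in t_jG_1$ we have $za_jz^{-1}=t_ja_jt_j^{-1}$, which is close to $a$. This proves (i), and (ii) is clear.

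In the remaining case the Lie algebra $\fg$ of $G$ is not nilpotent. Its lower central series $\fg_1=\fg$, $\fg_{k+1}=[\fg,\fg_k]$ stabilizes at an ideal $\fg_\infty\ne0$. By (G1), $\Ad G$ preserves a norm on a minimal non-zero invariant subspace of $\fg_\infty$. Take a small $A\ne0$ in this subspace and a fine net $A_1,\dots,A_q$ of its orbit. Then (i) holds for $a=e^A$ and $a_j=e^{A_j}$.

To prove (ii), fix a basis $(E_i^k)$ of each $\fg_k$, taking the same basis whenever $\fg_k=\fg_\infty$. Let $\eta>0$ be small. Choose the $O_l$ so that the points $\log\gamma_l$ are always $\eta^2$-dense in a fixed ball around $0$. We claim that there are words $s_i^k$ of length at most $C_1^k$ with
\begin{equation}\label{SK}
\tilde E_i^k:=\eta^{-k}\log s_i^k\in\fg_k,\qquad|\tilde E_i^k-E_i^k|\le C_2\eta,
\end{equation}
where $C_1$ and $C_2$ depend only on $G$.

This is clear for $k=1$. Assume it for $k$. The linear map $(P_j)\mapsto\sum_j[P_j,\tilde E_j^k]$, $P_j\in\fg$, is onto $\fg_{k+1}$, and it has a uniformly bounded right inverse when $\eta$ is small. Solve $\sum_j[P_j,\tilde E^k_j]=E_i^{k+1}$, and choose $l_j$ with $|\log\gamma_{l_j}-\eta P_j|\le\eta^2$. Put $s_i^{k+1}=\prod_j[\gamma_{l_j},s_j^k]$. By the Campbell--Hausdorff formula, $\log s_i^{k+1}$ lies in $\fg_{k+1}$ and equals $\eta^{k+1}E_i^{k+1}+O(\eta^{k+2})$. The implied constant does not depend on $k$ or $C_2$, once $\eta$ is small. The length grows by a factor of at most $4\dim\fg$. This proves the claim.

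Now let $k\ge2$ with $\fg_k=\fg_\infty$, and let $C_3$ be a large constant. Suppose that $\log g\in\fg_\infty$ and $|\log g|\le C_3\eta^k$. By \eqref{SK} there are integers $m_i=O(1/\eta)$ with $|\log g-\sum m_i\log s_i^{k+1}|\le\frac12C_3\eta^{k+1}$. Then the logarithm of $\big(\prod_i(s_i^{k+1})^{m_i}\big)^{-1}g$ lies in $\fg_\infty$ and has norm at most $\frac12C_3\eta^{k+1}+O(\eta^{2k})\le C_3\eta^{k+1}$.

Iterate this, starting from $g=e^{A_j/M}$ with a large integer $M=M(\eta)$, and take $M$-th powers. For every $k$ we obtain a word of length at most $C(\eta)C_1^k$ within distance $C(\eta)\eta^k$ of $a_j$. This gives (ii) if $\eta^{-\ve}\ge C_1$.
\end{proof}

\section{The local limit theorem in the irreducible case}\label{SecLLT}

\subsection{Asymptotic invariance}
Let $H$ be the set of all $a\in G$ such that, for every $F\in C_c(G)$ and every $L'$,
$$
\lim_{n\to\infty}n^{D/2}\sup\big|\bbE_{0,\om}\big[(F(axS_n)-F(xS_n))W\big]\big|=0.
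$$
The supremum is over all $x\in G$, all $\om$, and all functions $W$ of $\xi_{n-L'+1},\dots,\xi_n$ with $|W|\le1$. Since $x$ and $F$ are arbitrary, $H$ is a normal subgroup. By Proposition \ref{Large}(i) it is closed.

\begin{proposition}\label{Inv}
$H=G$.
\end{proposition}
\begin{proof}
Suppose not. Apply Lemma \ref{Words} to $G/H$ and lift the resulting element to $a\in G\setminus H$. We will show that $a^{-1}\in H$, which is a contradiction.

Let $u$ be an independent random element of $G$ with a smooth density $\varphi$ supported in $B$. By Proposition \ref{Large}(i) we may take $F$ smooth and let $\varphi$ approximate the point mass at $e$. So it is enough to prove that, for fixed $F$, $\varphi$ and $L'$,
$$
I_n:=n^{D/2}\,\bbE\big[(F(a^{-1}uxS_n)-F(uxS_n))W\big]\to0
$$
uniformly in $x$, $W$ and the initial state. We use a large number $\Lambda$, a small neighborhood $V$ of $e$ and a large integer $m$. They are chosen in this order, and they stay fixed as $n\to\infty$.

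\smallskip
\emph{Step 1: reduction to an $L^1$ estimate.} Use the blocks of \S\ref{Blocks} with $k_0=n-2m$ and $L=J=\lfloor m^{1/8}\rfloor$. Let
\begin{equation}\label{hi}
h_i(z)=n^{D/2}\,\bbE\big[\varphi\big(z(xS_{k_0}g_1\cdots g_i)^{-1}\big)\,\big|\,\cY\big].
\end{equation}
This is $n^{D/2}$ times the conditional density of $uxS_{k_0}g_1\cdots g_i$. It is $\cY_i$-measurable, and $h_{i+1}=h_i*\mu_{i+1}$, where $\mu_{i+1}$ is the law of $g_{i+1}$ given $\cY$.

Replace $S_{k_0,n}$ by $g_1\cdots g_ir_i$ in $I_n$. Before and after the replacement, the integrand vanishes unless $xS_{k_0-L}\in B^{Cm}$. This event has probability at most $m^Cn^{-D/2}$, so by \eqref{blocks} the error is $O(m^{-\infty})$. By Proposition \ref{Large}(i) and \eqref{quasi},
$$
\bbE\big[|F(zr_i)|\,\big|\,\cY_i\big]\le C\varpi(z),\qquad\text{where }\varpi(z)=w(v(z^{-1}),2m)\le m^{-D/2}.
$$
Given $\cY_i$, the pair $(r_i,W)$ is independent of $uxS_{k_0}g_1\cdots g_i$. Hence
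$$
|I_n|\le C\,\bbE\int|h_i(az)-h_i(z)|\,\varpi(z)\,dz+O(m^{-\infty}).
$$

Let $Q_\Lambda=\{z:\|(v(z^{-1}),2m)\|\le\Lambda\sqrt m\}$. Multiplying $z$ on either side by elements of $B^{\lfloor\sqrt m\rfloor}$ changes this norm by a bounded factor. So \eqref{amalgam} and \eqref{Haar} give
\begin{equation}\label{mass}
|Q_\Lambda|+\bbE\int_{Q_\Lambda}h_i\le C_\Lambda m^{D/2},\qquad\bbE\int_{G\setminus Q_\Lambda}(h_i(az)+h_i(z))\,\varpi(z)\,dz\le\frac C\Lambda.
\end{equation}
Writing $Q=Q_\Lambda$, we obtain for every $i\le J$
\begin{equation}\label{In}
|I_n|\le\frac C\Lambda+Cm^{-D/2}\,\bbE\int_{Q}|h_i(az)-h_i(z)|\,dz+O(m^{-\infty}).
\end{equation}

\emph{Step 2: a priori properties of $h_i$.} Put $Q'=QB^{\lfloor\sqrt m\rfloor}$ and $Q''=Q'B^{\lfloor\sqrt m\rfloor}$. These sets lie in $Q_{C\Lambda}$. Since $v$ is a quasi-isometry, their elements have word length at most $m^C$. For such $z$, the integrand in \eqref{hi} vanishes unless $xS_{k_0-L}$ has word length at most $m^C$. This event is independent of $\cY$ and has probability at most $m^Cn^{-D/2}$. Using $zb=(zbz^{-1})z$ and \eqref{dist}, we find an exponent $C_0$, independent of $V$ and $m$, such that
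\begin{equation}\label{poly}
h_i\le m^{C_0}\text{ on }Q'',\qquad|h_i(zb)-h_i(z)|\le m^{C_0}d(b,e)\quad(z\in Q',\ b\in B).
\end{equation}

The same argument shows that for fixed $m$ all the possible functions $h_0$ lie in one compact subset of $C(G)$. By the definition of $H$, for $g\in H$ and $F_1\in C_c(G)$ we have
$$
\bbE\Big|\int F_1(z)(h_0(gz)-h_0(z))\,dz\Big|\to0\qquad(n\to\infty).
$$
By compactness this invariance holds locally uniformly in $g$ and $z$, and it is preserved by the right convolutions. So for every compact $E\subset G$,
\begin{equation}\label{Hinv}
\bbE\sup\{|h_i(z)-h_i(z')|:z,z'\in E,\ Hz=Hz'\}\to0\qquad(n\to\infty).
\end{equation}

\emph{Step 3: entropy.} Let $h_i^\circ=(h_01_{Q''})*\mu_1*\dots*\mu_i$. Since $g_1\cdots g_i\in B^{2LJ}$, we have $h_i^\circ=h_i$ on $Q'$, and the support of $h_i^\circ$ has measure at most $C_\Lambda m^{D/2}$. All the $h_i^\circ$ have the same mass $\mathfrak m$, and $\bbE\mathfrak m\le C_\Lambda m^{D/2}$ by \eqref{mass}.

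Put $\mathcal E_i=\int h_i^\circ\log h_i^\circ$. By \eqref{poly}, $\mathcal E_0\le C_0\mathfrak m\log m$. Since $t\log t\ge-1$, we have $\mathcal E_J\ge-C_\Lambda m^{D/2}$. As $G$ is unimodular, $\mathcal E_i-\mathcal E_{i+1}$ is the $\mu_{i+1}$-average over $g$ of the relative entropy of $h_i^\circ(\cdot\,g^{-1})$ with respect to $h_{i+1}^\circ$. Pinsker's inequality gives
$$
\int\|h_i^\circ(\cdot\,g^{-1})-h_{i+1}^\circ\|_1^2\,d\mu_{i+1}(g)\le2\mathfrak m\,(\mathcal E_i-\mathcal E_{i+1}).
$$
Fix $i<J$ with $\bbE[\mathcal E_i-\mathcal E_{i+1}]\le C_\Lambda m^{D/2}J^{-1}\log m$. Write $h=h_i$ and $\ell(\gamma)=\|h_i^\circ(\cdot\,\gamma)-h_i^\circ\|_1$. The function $\ell$ is symmetric and subadditive. By the Cauchy--Schwarz inequality and Lemma \ref{Switch}, for every non-empty open $O$ and large $m$,
\begin{equation}\label{ent}
\bbE\inf_O\ell\le C_{O,\Lambda}\,m^{D/2-1/20}.
\end{equation}

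\emph{Step 4: from right invariance to left invariance.} Put $\rho=m^{-C_0-1}$ and $\ve=1/(40(C_0+1))$. Apply Lemma \ref{Words} in $G/H$ with this $\ve$ and the image of $V$, and lift the open sets to relatively compact open sets $O_l\subset G$. For any $\gamma_l\in O_l$ we get words $s_1,\dots,s_q$ of length at most $C_Vm^{1/40}$ and elements $b_j$ with $d(b_j,e)\le C\rho$. They have the property that for every $z$ there are $j$ and $g\in V$ with $g^{-1}az\in Hzs_jb_j$.

For $z\in Q$, compare the values of $h$ at the points
$$
az,\qquad g^{-1}az,\qquad zs_jb_j,\qquad zs_j,\qquad z.
$$
We estimate the four consecutive differences.
\begin{itemize}
\item The first is at most the value at $az$ of the function \eqref{hi} with $\varphi$ replaced by $\varphi_V=\sup_{g\in V}|\varphi(g^{-1}\cdot)-\varphi|$. As in \eqref{mass}, its expected integral over $Q$ is at most $C_\Lambda m^{D/2}\|\varphi_V\|_1$.
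\item The second is controlled by \eqref{Hinv}, with a compact set $E$ which does not depend on $n$ or on the $\gamma_l$.
\item The third is $O(1/m)$ by \eqref{poly}.
\item Since $Qs_j\subset Q'$, the integral of the fourth over $Q$ is at most $\sum_j\ell(s_j)\le C_Vm^{1/40}\sum_l\ell(\gamma_l)$.
\end{itemize}
Take the infimum over the $\gamma_l$ and use \eqref{ent} and \eqref{In}. We get
$$
\limsup_{n\to\infty}\,\sup|I_n|\le\frac C\Lambda+C_\Lambda\|\varphi_V\|_1+C_{\Lambda,V}\,m^{-1/40}.
$$
Let $m\to\infty$, then shrink $V$, then let $\Lambda\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{Main}}
Take arbitrary sequences of points $z_n$ and of initial states, and define signed measures by
$$
\nu_n(F)=n^{D/2}\,\bbE_{0,\om}[F(z_n^{-1}S_n)W_n].
$$
By Proposition \ref{Large}(i), $|\nu_n|(zB)\le C$ for all $z$. Pass to a subsequence along which $\nu_n\to\nu$ vaguely and $n^{D/2}p_n(v(z_n))\bbE W_n\to A$. We must show that $\nu=A\,dg$.

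Let $W_n^L$ be computed from the reference state at time $n-L$. It is a function of the last $L$ noise variables, and $\bbE[|W_n-W_n^L|\,|\,\cF_{n-L}]=O(L^{-\infty})$. Also, $F(z_n^{-1}S_n)\ne0$ forces $z_n^{-1}S_{n-L}\in B^{L+C}$, which has probability at most $CL^Cn^{-D/2}$. So replacing $W_n$ by $W_n^L$ changes $\nu_n(F)$ by $O(L^{-\infty})$. By Proposition \ref{Inv}, $\nu$ is left invariant, that is, $\nu=A'dg$ for some $A'$.

The function $\Phi_R$ is continuous and rapidly decreasing, and $|\nu_n|(zB)\le C$. Hence $\nu_n(\Phi_R)\to A'\int\Phi_R$. Letting $R\to\infty$ and using Proposition \ref{Large}(ii) gives $A'=A$. \qed

\section{Applications}

\subsection{Random walks and inhomogeneous Markov chains}
\begin{proof}[Proof of Theorem \ref{iid}]
Take trivial states and $f_j=\xi_j$. Only Assumption \ref{AssI} needs checking. Let $E$ be the support of $\mu$. The support of $\lambda_{k,\om,L}$ is $E^LE^{-L}$, which is symmetric, contains $e$ and increases with $L$. Let $H$ be the closed subgroup generated by these sets. For $a\in E$ we have $aHa^{-1}\subset H$ and $E\subset Ha$. So $H=G$, and every non-empty open set meets some $(E^LE^{-L})^M$.
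\end{proof}

\begin{proof}[Proof of Theorem \ref{Doeblin}]
Use the noise of Example \ref{Ex} and $L=1$. If both copies of the coin at time $k+1$ and the common coin at time $k+2$ show heads, then $\gamma=f'_{k+1}f_{k+1}^{-1}$. Thus $\lambda_{k,\om,1}\ge\delta^3\mu_{k+1}*\check\mu_{k+1}$, where $\check\mu$ is the image of $\mu$ under inversion. For a non-empty open $O$, the functions $\mu\mapsto(\mu*\check\mu)^{*M}(O)$ are lower semicontinuous. The sets where they are positive increase with $M$ and cover $\mathcal K$. By compactness, one of them is bounded below on $\mathcal K$ by a positive constant.
\end{proof}

\subsection{Gibbs measures and two sided functions via Sinai's lemma}
We need one more consequence of Lemma \ref{Words}.

\begin{lemma}\label{Conj}
Let $H$ be a closed subgroup of $G$. Suppose that for every finite family of non-empty open sets, some conjugate of $H$ meets all of them. Then $H=G$.
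\end{lemma}
\begin{proof}
Passing to a quotient, we may assume that $\bigcap_zzHz^{-1}=\{e\}$. Suppose that $G\neq\{e\}$, and take $a$ from Lemma \ref{Words}. Given $V$, some conjugate $H'$ of $H$ meets all the $O_l$. Since $H'$ is closed, it contains the corresponding $a_j$. So $a\in VzH'z^{-1}$ for all $z$. As $V$ is arbitrary, $a$ lies in every conjugate of $H$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Gibbs}]
\emph{Step 1: reduction to one sided functions.} If $x$ and $y$ agree at all large positive indices, respectively at all large negative indices, put
$$
h^s(x,y)=\lim S_n(x)S_n(y)^{-1},\qquad h^u(x,y)=\lim S_n(\sigma^{-n}x)^{-1}S_n(\sigma^{-n}y).
$$
By \eqref{dist} these limits converge exponentially fast. They are H\"older on the pairs which agree beyond a given index. Both satisfy
\begin{equation}\label{equiv}
h(x,y)h(y,y')=h(x,y'),\qquad h(\sigma x,\sigma y)=f(x)^{-1}h(x,y)f(y).
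\end{equation}
Let $x^*$ agree with $x$ at the indices $i\le0$ and have a future which depends only on $x_0$. Put $U_0(x)=h^u(x,x^*)$. The H\"older function
$$
U_0(x)^{-1}f(x)U_0(\sigma x)=f(x^*)\,h^u(\sigma(x^*),(\sigma x)^*)
$$
depends only on $(x_i)_{i\le1}$ and is not reducible. In Steps 2 and 3 we replace $f$ by this function.

\smallskip
\emph{Step 2: regularity.} Take $\om_j=(x_i)_{i\le j}$ and $f_j=f(\sigma^{j-1}x)$. Let $P(s|\om)$ be the probability of the next symbol $s$ given the past $\om$. On allowed transitions it is positive and has a H\"older logarithm \cite{Bow}. Let $\xi_j$ be a family of independent standard exponential variables $\xi_j(s',s)$. If $\om$ ends with $s'$, append the allowed symbol $s$ which minimizes $\xi_j(s',s)/P(s|\om)$. Started from the law of the past, this generates $\mu$.

Two trajectories move independently while their last symbols differ. So they reach a common symbol in a bounded time with probability bounded below. If their last $m\ge1$ symbols agree, then the next ones agree with probability at least $\max(c,1-Ce^{-cm})$. Hence each run of agreement lasts forever with probability bounded below, and the lengths of the finite runs have exponential tails. It follows that the last time of disagreement has an exponential tail. Thus H\"older functions of $\om_j$ are regular. Assumption \ref{AssD} holds by stationarity.

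\smallskip
\emph{Step 3: uniform irreducibility.} A \emph{path} is a finite sequence of points in which each consecutive pair is marked as stable or unstable and belongs to the domain of $h^s$ or $h^u$ accordingly. Its holonomy is the ordered product of the corresponding values. Fix $p\in\Sigma$, and let $H$ be the closure of the group of holonomies of loops at $p$.

Let $U(x)$ be the holonomy of a path with two legs from $p$ to $x$. We take the middle point to consist of the past of $x$, a connecting word depending on $x_0$, and the future of $p$, so that $U$ is continuous. Put $a=f(p)U(\sigma p)^{-1}$. Applying $\sigma$ to loops and paths and using \eqref{equiv}, we get $a^{-1}Ha=H$ and $a^{-1}U(x)f(x)U(\sigma x)^{-1}\in H$. Since $f$ is not reducible, $H=G$.

For a past $\om$, let $H(\om)$ be the closed group generated by the elements $h^s(x,y)$, where $x$ and $y$ both extend $\om$ and agree at all large indices. We claim that $H(\om)=G$. Take finitely many loops at $p$ and a large $m$. Modify each of their vertices outside $[-m,m]$ so that it coincides with a copy of $\om$ up to the index $-2m$ and with $p$ from the index $2m$ on. Use connecting words which depend only on the symbol at $-m$, respectively at $m$.

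We obtain loops at a common point $p'$, whose holonomies tend to the original ones as $m\to\infty$. All the new vertices $x$ agree with $p'$ in both tails. So by \eqref{equiv} the new holonomies lie in the group generated by the elements $h^s(p',x)h^u(x,p')$. Shifting by $\sigma^{-2m}$ conjugates all these elements by one element of $G$. After the shift the factors $h^u$ equal $e$, because the points share the past $\om$ and $f$ is one sided. Thus the new holonomies lie in one conjugate of $H(\om)$. Lemma \ref{Conj} proves the claim.

Given a non-empty open $O$ and a past $\om$, it follows that $O$ contains a product of $M$ elements $h^s(x,y)$, where each pair extends $\om$ and agrees from some index $L$ on. We may increase $L$, and we may increase $M$ by adding pairs with $x=y$. By continuity, the product stays in $O$ if $\om$ is perturbed slightly and each pair is given an arbitrary common continuation beyond a large fixed index. By Step 2, a trajectory and its resampled copy form such a pair with probability bounded below. Since the space of pasts is compact, Assumption \ref{AssI} follows.

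\smallskip
\emph{Step 4: back to two sided functions.} Let $\bar S_n$ denote the product of the one sided function, so that $S_n=U_0\bar S_n(U_0\circ\sigma^n)^{-1}$. Theorem \ref{Main} applies to $\bar S_n$. By Proposition \ref{Large}(i) and uniform approximation by sums of products, it also applies to continuous compactly supported functions of the pair $(z^{-1}\bar S_n,\om_n)$. We use the function
$$
(g,\om)\mapsto\bbE_\mu\big[F(gU_0^{-1})A_2\,\big|\,\text{past}=\om\big],
$$
whose integral is $\mu(A_2)\int F$.

First let $F$ be smooth and $A_1$ be H\"older, and put $L=\lfloor n^{1/4}\rfloor$. By \eqref{dist}, the factors $A_1$ and $U_0$ at time zero can be replaced by functions of $\om_L$, with an error $O(n^{-\infty})$. Condition on $\om_L$ and apply Theorem \ref{Main} to the remaining $n-L$ steps, at the point $z'=(U_0\bar S_L)^{-1}z$.

Up to the action of $K$, the point $(v(z'),n-L)$ is a left translate of $(v(z),n)$ by an element of norm $O(L)=o(\sqrt n)$. The kernels are $K$-invariant and their rescalings converge in the Schwartz space. So $p_{n-L}(v(z'))=p_n(v(z))+o(n^{-D/2})$ uniformly in $z$. This proves the theorem for such $F$ and $A_1$. In particular $\sup_z\mu(S_n\in zB)=O(n^{-D/2})$, and the general case follows by uniform approximation.
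\end{proof}

\end{document}
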